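\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newenvironment{proof}{\noindent\emph{Proof.} }{\hfill\rule{2mm}{2mm}\medskip}
\newcommand{\head}[1]{\medskip\noindent{\bf #1}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\e}{\epsilon}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\tr}{\mathrm{tr}\,}

\begin{document}
\title{Lyapunov spectra of closed geodesics and\\ rank one symmetric spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that a closed negatively curved manifold is locally symmetric if the Lyapunov spectrum of each closed geodesic is proportional to that of a fixed complex, quaternionic or Cayley hyperbolic space. The factor of proportionality may vary with the geodesic. Butler proved this for metrics close to a symmetric one. The main step is a Tukia type theorem on the ideal boundary, which adapts the layer by layer method of Dymarz.
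\end{abstract}

\section{Introduction}

Let $M$ be a closed Riemannian manifold of negative curvature. The \emph{Lyapunov spectrum} of a closed geodesic $\gamma$ of length $\ell(\gamma)$ is the list of numbers $\ell(\gamma)^{-1}\log|\mu|$, where $\mu$ runs with multiplicity over the expanding eigenvalues of the linearized Poincar\'e map. For a locally symmetric manifold this list is proportional to $(1,\ldots,1)$ or to $(1,\ldots,1,2,\ldots,2)$. We prove the converse in the second case.

\begin{thm}\label{main}
Let $M$ be a closed connected $C^\infty$ Riemannian manifold of negative sectional curvature, and let $k,l\geq1$ satisfy $k+l=\dim M-1$. Suppose that for each closed geodesic $\gamma$ there is $\lambda(\gamma)>0$ such that the Lyapunov spectrum of $\gamma$ consists of $\lambda(\gamma)$, repeated $k$ times, and $2\lambda(\gamma)$, repeated $l$ times. Then $M$ is locally symmetric.
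\end{thm}

\noindent In particular $\lambda$ is constant, and $(k,l)$ is $(2m-2,1)$, $(4m-4,3)$ or $(8,7)$. We assume nothing about the pinching or the homotopy type of $M$.

Butler \cite{B1} proved the corresponding statement for $l=0$ and $\dim M\geq3$. Together the two theorems say that, in dimension at least three, $M$ is locally symmetric if and only if the spectra of its closed geodesics are all proportional to the spectrum of one rank one symmetric space. For the spaces of nonconstant curvature, Butler \cite{B2} proved this in a neighborhood of the symmetric metric, which left the global problem open. Related characterizations under curvature bounds are due to Hamenst\"adt \cite{H1} and to Connell, Nguyen and Spatzier \cite{CNS}.

If $\lambda(\gamma)$ is assumed to be constant, then Liouville measure has maximal entropy, and Theorem \ref{main} follows from the solution of Katok's entropy conjecture in the recent preprint \cite{OA}. That deduction is unavailable when $\lambda$ may vary, and we make no use of \cite{OA}.

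Most of our work goes into the following theorem. A homeomorphism $f$ between open subsets of a Carnot group is called \emph{conformal} if $d(f(x),f(x'))/d(x,x')$ has a finite positive limit as $x'\to x$, for every $x$. Here $d$ is a Carnot--Carath\'eodory metric.

\begin{thm}\label{boundary}
Let $M$ be as in Theorem \ref{main}. After replacing $M$ by a finite cover, there are a Carnot group $N$ of step two and a homeomorphism $F:\partial\widetilde M\to N\cup\{\infty\}$ such that every element of $F\pi_1(M)F^{-1}$ is conformal away from $\infty$ and its preimage.
\end{thm}

\head{Geometry.} Dymarz \cite{D} studies $\R^n$ with the distances $\max_i|x_i-y_i|^{1/\alpha_i}$. Their quasisimilarities need not be differentiable, but they preserve a flag and can be differentiated along its layers. She therefore runs Tukia's argument \cite{T} one layer at a time: find an invariant conformal structure on the layer, then straighten it by zooming in at a point of approximate continuity. Dymarz, Fisher and Xie \cite{DFX} extended the method to nilpotent groups. In our setting the unstable bundle has a slow layer $H$ and a fast layer $V$. Unstable leaves are charts on $\partial\widetilde M$, and the flow acts in them much like the dilations of Dymarz's distance with $(\alpha_1,\alpha_2)=(1,2)$.

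\head{Conformal structures.} The new difficulty is that no homogeneous model is given. The slow layer is only a H\"older distribution. Along the fast leaves it might oscillate with exponent $1/2$, in which case its Lie bracket would be meaningless and its integral curves might branch. We show that this oscillation and its stable counterpart together make the leading contribution to the holonomy of a small loop. The conformal structure on $H$ forces that contribution to vanish on $H$. This gives enough regularity to define a bracket, and zooming in shows that the bracket is constant.

\head{Proof outline.} Section \ref{prelim} constructs the layers and the charts. Section \ref{slow} finds the conformal structure on $H$. Sections \ref{loops} and \ref{twist} confine the oscillation of $H$ to a proper subbundle $V'$ of $V$. Section \ref{bracket} constructs the bracket modulo $V'$, and Section \ref{fast} shows that $V'=0$. In Section \ref{application} we identify $\pi_1(M)$ with a lattice and compare marked length spectra.

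Several ingredients come from earlier work. The proof of Lemma \ref{splitting} is that of DeWitt and Gogolev \cite{DG}, and Lemma \ref{paths} is a form of Foulon's argument against invariant foliations \cite{F}. Combining Foulon's argument with the reduction theorem of Kalinin and Sadovskaya is an idea of Butler \cite{B1}. Recognizing a symmetric space from a Carnot metric on its boundary goes back to Hamenst\"adt \cite{H1}.

\section{Preliminaries}\label{prelim}

From now on $M$ satisfies the hypotheses of Theorem \ref{main}. We write $\Gamma=\pi_1(M)$ and $\partial=\partial\widetilde M$. Thus $\partial$ is a sphere of dimension $k+l\geq2$.

\subsection{Standard definitions.}

\head{Geodesic flow.} Let $\alpha$ be the contact form on the unit tangent bundle $SM$, let $\omega=d\alpha$, and let $\iota(p)=-p$. Let $E$ be the quotient of $T(SM)$ by the flow direction. This is a smooth bundle with symplectic form $\omega$ and an invariant Lagrangian splitting $E=E^u\oplus E^s$.

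We lift everything to $S\widetilde M$ without changing notation. A vector $p$ there has endpoints $p^-,p^+\in\partial$, and its weak leaves are
$$W^{cs}(p)=\{q\mid q^+=p^+\},\qquad W^{cu}(p)=\{q\mid q^-=p^-\}.$$
Every weak leaf projects densely to $SM$. The pairs $(\gamma^-,\gamma^+)$ of repelling and attracting fixed points of elements of $\Gamma$ are dense in $\partial\times\partial$.

\head{Change of time.} Let $j(p)$ be the trace of the second fundamental form of the unstable horosphere, and put $r=(j+j\circ\iota)/(2k+4l)$. This function is positive and H\"older, and its integral over a closed geodesic is $\lambda(\gamma)\ell(\gamma)$. Choose a smooth $\iota$-invariant function $r_0>0$ with $|r/r_0-1|\leq\e_0$. Here $\e_0$ is a small constant on which we impose two conditions below.

Dividing the generator of the geodesic flow by $r_0$ gives a smooth Anosov flow $\varphi^t$ that preserves a volume. Set
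$$\tau=\tau(p,t)=\int_0^t (r/r_0)(\varphi^{t'}p)\,dt',\qquad\mbox{so that}\qquad |\tau-t|\leq\e_0|t|.$$
Let $W^u,W^s$ be the strong leaves of $\varphi$. We identify $T_pW^u(p)$ with $E^u_p$. We also identify $W^u(p)$ with $\partial\setminus\{p^-\}$ by $x\mapsto x^+$, and call it \emph{the chart at $p$}. Since $\iota\varphi^t=\varphi^{-t}\iota$, every statement about unstable leaves has a stable counterpart.

\head{Constants.} The letter $\e$ denotes an arbitrarily small positive number, which may be replaced by a fixed multiple from line to line. Implied constants may depend on it. The exponent $\theta\in(0,1)$ depends only on $M$ and $\varphi$, and we decrease it finitely many times.

\head{Small quadrilaterals.} Let $x\in W^u(p)$ and $y\in W^s(p)$ be within a small distance $\rho$ of $p$, and let $w=W^{cs}(x)\cap W^u(y)$. The tangent spaces of the strong leaves are H\"older. Hence, in smooth local coordinates,
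\begin{equation}\label{par}
w-x-y+p=O(\rho^{1+\theta}),\qquad w\in W^s(\varphi^tx)\ \mbox{ for some }t=O(\rho^{1+\theta}).
\end{equation}

\head{Cross ratio.} The form $\alpha$ is closed on each weak leaf. For $\{\xi,\xi'\}\cap\{\eta,\eta'\}=\emptyset$, let $b(\xi,\xi';\eta,\eta')$ be the integral of $\alpha$ over a loop made of four paths lying successively in
$$\{q^-=\eta\},\quad\{q^+=\xi'\},\quad\{q^-=\eta'\},\quad\{q^+=\xi\}.$$
This is the cross ratio of \cite{O}. It is continuous, $\Gamma$-invariant and additive in each pair, and
$|b(\gamma^+,\gamma^-;\eta,\gamma\eta)|=2\ell(\gamma)$. For a small quadrilateral, Stokes' theorem gives
\begin{equation}\label{stokes}
b(p^+,x^+;p^-,y^-)=\omega(x-p,y-p)+O(\rho^{2+\theta}).
\end{equation}

\subsection{The two layers.}

\begin{lemma}\label{splitting}
There is a H\"older invariant splitting $E=V\oplus H\oplus H^s\oplus V^s$, with $E^u=V\oplus H$, $\dim H=k$ and $\dim V=l$, such that
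$$e^{i\tau-\e|t|}\lesssim|D\varphi^t v|\lesssim e^{i\tau+\e|t|}\qquad(t\in\R)$$
for unit vectors $v$ in the four summands, where $i=2,1,-1,-2$ respectively.
\end{lemma}
\begin{proof}
Code $\varphi$ by a suspension over a transitive subshift of finite type \cite{Bo}. Let $c_i$ be the sum of the $i$ largest entries of $(2,\ldots,2,1,\ldots,1)$. Then $e^{-c_i\tau}\Lambda^iD\varphi|_{E^u}$ defines a H\"older cocycle $B_i$ over the shift, whose spectral radius on every periodic orbit is one. By \cite[Theorem 1.3]{K1}, this implies $\|B_i(x,n)\|\lesssim e^{\e n}$.

For a lower bound, let $y$ be a periodic sequence, of period $n'=(2m+1)n+O(1)$, that agrees with $x$ on $[-mn,(m+1)n]$. If $m$ is large, depending only on $B_i$, then $\|B_i(y,n)-B_i(x,n)\|\lesssim e^{-n}$. Also
$$1\leq\|B_i(y,n')\|\lesssim e^{2m\e n}\|B_i(y,n)\|.$$
Therefore $\|B_i(x,n)\|\gtrsim e^{-\e n}$.

It follows that $D\varphi^t|_{E^u}$ has $l$ singular values equal to $e^{2\tau}$ and $k$ equal to $e^{\tau}$, up to factors $O(e^{\e t})$. A uniform exponential gap in the singular values gives a dominated splitting $E^u=V\oplus H$ by \cite[Theorem A]{BG}. A dominated splitting of a H\"older cocycle is H\"older, and the singular values on its summands are comparable to those of the whole cocycle. Finally, let $H^s,V^s$ be the images of $H,V$ under $D\iota$.
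\end{proof}

\noindent Since $\omega$ is invariant, it pairs $H$ with $H^s$ and $V$ with $V^s$, and all other pairs of summands are orthogonal. The rates of $\varphi$ are within $O(\e_0)$ of $\pm1,\pm2$. By the bunching theorem of \cite{Ha}, we may take $\e_0$ so small that $E^u$ and $E^s$ are H\"older with exponent $9/10$.

\head{Holonomy.} For nearby points $q,q'$, let $I_{q,q'}:E_q\to E_{q'}$ be translation along the short geodesic, for a fixed smooth connection and metric. The distortion of $D\varphi^t$ on $H$ and on $V$ is subexponential. So on each of these bundles the limit
$$\Pi_{q,q'}=\lim_{t\to\infty}D\varphi^{-t}\circ\mathrm{proj}\circ I_{\varphi^tq,\varphi^tq'}\circ D\varphi^t\qquad(q'\in W^s(q))$$
exists and depends H\"older continuously on $(q,q')$; see \cite{KS1}. The same holds on unstable leaves, with $t\to-\infty$. Composing with $D\varphi^t$ defines $\Pi_{q,q'}$ whenever $q$ and $q'$ lie in a common weak leaf.

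Let $K_p\subset GL(H_p)\times GL(V_p)$ be the group of holonomies of loops in $SM$ made of paths in weak leaves. A subbundle, tensor or conformal structure is \emph{parallel} if it is invariant under all holonomies. Parallel objects are H\"older, and correspond to $K_p$-invariant objects at one point. The cocycle $k\log|\det D\varphi^t|_V|-2l\log|\det D\varphi^t|_H|$ vanishes on closed orbits, so Liv\v sic's theorem gives
\begin{equation}\label{det}
|\det B|^k=|\det A|^{2l}\qquad\mbox{for all }(A,B)\in K_p.
\end{equation}

\noindent We use the following result of Kalinin and Sadovskaya \cite{KS1}, in the form for flows given in \cite[Section 2]{B1}.

\head{Reduction Theorem.} \emph{Consider a H\"older linear cocycle over $\varphi$ with uniformly subexponential distortion.
\begin{enumerate}
\item Every measurable invariant subbundle agrees almost everywhere with a parallel one.
\item On some finite cover there is a flag of parallel subbundles whose successive quotients carry parallel conformal structures.
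\end{enumerate}}

\noindent Since $\pi_1(SM)=\Gamma$, we may replace $M$ by a finite cover on which (2) holds for $H$ and $V$. By the Jordan--H\"older theorem, every irreducible subquotient of the action of $K_p$ on $H_p$ or $V_p$ then has an invariant conformal structure.

\subsection{Coordinates on unstable leaves.}

If $\e_0$ is small, the time one map of $\varphi$ has narrow band spectrum. The normal form theorem of \cite{GK,KS2} (see also \cite{K2}) then takes the following form.

\head{Normal Form Theorem.} \emph{There are $C^\infty$ diffeomorphisms
$$\Psi_p=(u_p,z_p):W^u(p)\to H_p\oplus V_p,\qquad\Psi_p(p)=0,\quad D\Psi_p(p)=\Id,$$
depending continuously on $p\in SM$ in the $C^\infty$ topology on compact sets, such that for $t\in\R$ and $x\in W^u(p)$,
\begin{align}
\Psi_{\varphi^tp}\,\varphi^t\,\Psi_p^{-1}(u,z)&=(D\varphi^tu,\ D\varphi^tz+P_t(u)),\label{flow}\\
\Psi_x\Psi_p^{-1}(u,z)&=(A(u-u_p(x)),\ Bz+P(u)).\label{base}
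\end{align}
Here $P_t$ is homogeneous quadratic, $P$ is a polynomial of degree at most two, and $A,B$ are linear isomorphisms.}

\medskip\noindent Summing over unit time intervals gives $\|P_t\|\lesssim e^{2\tau+\e|t|}$. The maps $A,B$ are equivariant under the flow and are H\"older close to $I_{p,x}$, so they are the holonomies $\Pi_{p,x}$. The level sets of $u_p$ are tangent to $V$, and we call them \emph{fast leaves}. We measure size in the chart at $p$ by
$$\|x\|_p=\max\{|u_p(x)|,\ |z_p(x)|^{1/2}\}.$$

\head{Slope and twist.} In these coordinates $H_x$ is the graph of a linear map $\beta_p(x):H_p\to V_p$, its \emph{slope}. For $x$ in the fast leaf through $p$ we write $s_p(x)=\beta_p(x)$ and call it the \emph{twist}. By (\ref{flow}) and (\ref{base}),
\begin{align}
s_{\varphi^tp}(\varphi^tx)&=D\varphi^t\,s_p(x)\,D\varphi^{-t},\label{equiv}\\
\beta_p(x')-\beta_p(x)&=\Pi_{p,x}^{-1}\,s_x(x')\,\Pi_{p,x}\qquad\mbox{if }u_p(x)=u_p(x').\label{slopediff}
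\end{align}

\begin{lemma}\label{slope}
If $\|x\|_p\leq1$, then $|\beta_p(x)|\lesssim\|x\|_p^{1-\e}$.
\end{lemma}
\begin{proof}
Choose $t$ with $e^{\tau(p,t)}=\|x\|_p^{-1+\e}$. By (\ref{flow}), $\varphi^tx$ is at bounded distance from $\varphi^tp$, so its slope is bounded. Now solve for $\beta_p(x)$ in
$$\beta_{\varphi^tp}(\varphi^tx)\,D\varphi^t=D\varphi^t\beta_p(x)+DP_t(u_p(x))$$
and apply Lemma \ref{splitting}.
\end{proof}

\subsection{Changes of chart.}

Let $h$ be the change of chart from $W^u(p)$ to $W^u(p')$. Thus $x$ and $hx$ lie in a common weak stable leaf. The next proposition differentiates $h$ along each layer.

\begin{prop}\label{change}
Let $x$ range over a compact subset of the domain of $h$. Suppose that $\Psi_x(x_1)=(u,z)$, and that $\delta=\|x_1\|_x$ is small. Then $(u',z')=\Psi_{hx}(hx_1)$ satisfies
$$u'=\Pi_{x,hx}u+O(\delta^{1+\theta}),\qquad z'=O(\delta^{3/2}).$$
If $u=0$, then also $z'=\Pi_{x,hx}z+O(\delta^{2+\theta})$.
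\end{prop}
\begin{proof}
By (\ref{flow}) we may assume that $hx\in W^s(x)$. Choose $t$ with $e^{\tau(x,t)}=\delta^{-3/4}$. The points $\varphi^thx$ and $\varphi^tx_1$ are within $O(\rho)$ of $\varphi^tx$, where $\rho=\delta^{1/4-\e}$. If $u=0$, we can take $\rho=\delta^{1/2-\e}$. The maps $\Psi$ are tangent to the identity and uniformly $C^2$, so (\ref{par}) gives
$$\Psi_{\varphi^thx}(\varphi^thx_1)=\Pi_{\varphi^tx,\varphi^thx}\Psi_{\varphi^tx}(\varphi^tx_1)+O(\rho^{1+\theta}).$$
Apply (\ref{flow}) with time $-t$. It multiplies the $H$ component by $O(\delta^{3/4-\e})$, and the $V$ component and the quadratic term by $O(\delta^{3/2-\e})$. The three estimates follow after decreasing $\theta$.
\end{proof}

\noindent A path in a chart is \emph{horizontal} if it is $C^1$ and tangent to $H$, that is, if $\dot z=\beta_p\dot u$. By Peano's theorem, every $C^1$ path in $H_p$ has, for a short time, a horizontal lift starting at any point above its initial point. We do not claim that the lift is unique.

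\begin{cor}\label{horiz}
If $x(t)$ is horizontal, then $hx(t)$ is horizontal, with velocity $\Pi_{x,hx}\dot x$. In particular,
$$\frac{d}{dt}u_{p'}(hx)=L(x)\frac{d}{dt}u_p(x),\qquad L(x)=\Pi_{p',hx}^{-1}\Pi_{x,hx}\Pi_{p,x},$$
and $L$ is locally H\"older.
\end{cor}
\begin{proof}
Use the chart at $x(0)$. We have $|u|\lesssim|t|$, and Lemma \ref{slope} gives
$$|\dot z|\lesssim\max\{|t|,|z|^{1/2}\}^{1-\e}.$$
Hence $\|x(t)\|_{x(0)}\lesssim|t|^{1-\e}$. Proposition \ref{change} now gives the velocity of $hx(t)$ at $t=0$, and likewise at all other times. This velocity is continuous. The last assertion holds because $h$ and the holonomies are locally H\"older.
\end{proof}

\noindent So it makes sense to speak of horizontal paths in $\partial$. We will apply the following lemma three times.

\begin{lemma}\label{paths}
Let $\mathcal C$ be a $\Gamma$-invariant family of paths $\kappa:[0,1]\to\partial$ with distinct endpoints and nowhere dense images. Suppose that every point of $\partial$ is the initial point of one of them. Let $\mathcal R$ be a closed subset of
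$$\mathcal T=\{(\xi,\xi',\eta)\in\partial^3\mid\eta\neq\xi,\xi'\}$$
that contains $(\kappa(0),\kappa(1),\eta)$ whenever $\kappa\in\mathcal C$ avoids $\eta$. Then $\mathcal R=\mathcal T$.
\end{lemma}
\begin{proof}
Take $\gamma\neq1$ and $\kappa\in\mathcal C$ with $\kappa(0)=\gamma^-$. By Baire's theorem, a dense set of points $\eta\neq\gamma^+$ avoids all the paths $\gamma^n\kappa$. For such $\eta$ we have $(\gamma^-,\gamma^n\kappa(1),\eta)\in\mathcal R$, and in the limit $(\gamma^-,\gamma^+,\eta)\in\mathcal R$. These triples are dense in $\mathcal T$.
\end{proof}

\section{Proving Theorem \ref{boundary}}

\subsection{Conformal structure on the slow layer.}\label{slow}

\begin{prop}\label{irred}
The only parallel subbundles of $H$ are $0$ and $H$. Consequently $H$ has a parallel conformal structure.
\end{prop}
\begin{proof}
Let $H'\neq0$ be parallel. By Corollary \ref{horiz}, tangency of a horizontal path to $H'$ does not depend on the chart. In the chart at $p$ it means that $\dot u_p\in H'_p$. Let $\mathcal C$ be the family of such paths with distinct endpoints.

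Let $\mathcal R$ consist of the triples with $u_p(\xi')-u_p(\xi)\in H'_p$, where $p^-=\eta$. This condition is closed, and by (\ref{flow}) and (\ref{base}) it does not depend on the choice of $p$. Lemma \ref{paths} shows that it always holds. Since $u_p$ is onto, $H'=H$. The second statement follows from the Reduction Theorem.
\end{proof}

\subsection{Holonomy of a small loop.}\label{loops}

For $y$ in the fast stable leaf through $p$, let $\check s_p(y):H^s_p\to V^s_p$ be the stable twist. Define $s'_p(y):V_p\to H_p$ by
$$\omega(s'_p(y)z,v)=-\omega(z,\check s_p(y)v)\qquad(z\in V_p,\ v\in H^s_p).$$
It satisfies the analogue of (\ref{equiv}).

\begin{lemma}\label{loop}
Let $p,x,y,w,\rho$ be as in (\ref{par}), with $x$ and $y$ in the fast unstable and fast stable leaves through $p$. Put $s=s_p(x)$ and $s'=s'_p(y)$. The holonomy of the loop $p\to y\to w\to x\to p$ is
$$(\Id+s's,\ \Id-ss')+O(\rho^{1+\theta}).$$
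\end{lemma}
\begin{proof}
We treat two cases together: $\mathcal E=E$ with $\mathcal F=V$, and $\mathcal E=\Lambda^{l+1}E$ with $\mathcal F=\Lambda^lV\wedge H$. Let $\mathcal F'$ be the sum of the other summands of $\mathcal E$. In both cases $\mathcal E$ is smooth, the cocycle on $\mathcal F$ has subexponential distortion, and $\mathcal F$ dominates $\mathcal F'$. Fix a smooth trivialization of $E$ near $p$.

For $q=p,x,y$, let $Y^q:\mathcal F_p\to\mathcal E_q$ be $\Pi_{p,q}$, and let $Z^q$ be its left inverse with kernel $\mathcal F'_q$. Let $Y^w=\Pi_{y,w}\Pi_{p,y}$. Let $Z^w$ be the left inverse of $\Pi_{x,w}\Pi_{p,x}$ with kernel $\mathcal F'_w$. The holonomy of the loop on $\mathcal F_p$ is $Z^wY^w$.

\head{Second differences.} Put
$$G_n(q,q')=D\varphi^n\circ I_{\varphi^{-n}q,\varphi^{-n}q'}\circ D\varphi^{-n}:\mathcal E_q\to\mathcal E_{q'}.$$
Suppose that $q'\in W^u(q)$ is at distance $O(\rho)$ from $q$, and that $v\in\mathcal F_q$ is a unit vector. Since $\mathcal F$ is dominant, $G_nv\to\Pi_{q,q'}v$, and
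$$|G_{n+1}v-G_nv|\lesssim e^{\e n}d(\varphi^{-n}q,\varphi^{-n}q')\lesssim\rho e^{-n/2}.$$
Thus $\Pi_{q,q'}v=G_nv+O(\rho e^{-n/2})$. In particular $Y^x-Y^p=O(\rho)$.

There is a constant $C$ such that $G_n$ is smooth, with $C^2$ norm $O(e^{Cn})$, on pairs at distance less than $e^{-Cn}$. It is the identity on the diagonal. So by (\ref{par}),
$$G_n(p,x)-\Id=O(e^{Cn}\rho),\qquad G_n(y,w)-G_n(p,x)=O(e^{Cn}\rho^{1+\theta}).$$
Together with $Y^y-Y^p=O(\rho^\theta)$, this gives
$$(Y^w-Y^y)-(Y^x-Y^p)=O(e^{Cn}\rho^{1+\theta}+\rho e^{-n/2}).$$
Choose $n$ with $e^{Cn}$ comparable to $\rho^{-\theta/2}$. After decreasing $\theta$, we get
$$Y^w=Y^x+Y^y-Y^p+O(\rho^{1+\theta}).$$

Apply the same argument to the dual cocycle with time reversed, for which the annihilator of $\mathcal F'$ is dominant. The time shift in (\ref{par}) contributes only $O(\rho^{1+\theta})$, so
$$Z^y-Z^p=O(\rho),\qquad Z^w=Z^x+Z^y-Z^p+O(\rho^{1+\theta}).$$
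Multiplying out and using $Z^qY^q=\Id$ for $q=p,x,y$, we find
\begin{equation}\label{product}
Z^wY^w=\Id+(Z^x-Z^p)(Y^y-Y^p)+O(\rho^{1+\theta}).
\end{equation}

\head{The leading term.} Extend $s$ and $s'$ by zero on the other summands of $E_p$. Write $s_*,s'_*$ for their actions on $\mathcal E_p$ as derivations. Both are $O(\rho^{1/2-\e})$ by Lemma \ref{slope}.

The bundle $V$ is smooth along unstable leaves, and $E^s$ is $9/10$-H\"older. So a map of the form $\Id+s+O(\rho^{9/10})$ takes $(V_p,H_p,E^s_p)$ to $(V_x,H_x,E^s_x)$. Next, $V$ and $H$ are the $\omega$-orthogonal complements of $E^u\oplus H^s$ and $E^u\oplus V^s$ respectively. So a map of the form $\Id+s'+O(\rho^{9/10})$ takes $(V_p,H_p)$ to $(V_y,H_y)$.

These facts determine the kernel of $Z^x$ and the image of $Y^y$. The maps themselves are then fixed by $Z^xY^p=\Id+O(\rho)$ and $Z^pY^y=\Id+O(\rho)$. Since $s_*Y^p=0$ and $Z^ps'_*=0$, we obtain
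$$Z^x-Z^p=-Z^ps_*+O(\rho^{9/10}),\qquad Y^y-Y^p=s'_*Y^p+O(\rho^{9/10}).$$
Substituting in (\ref{product}) gives
$$Z^wY^w=\Id-Z^p[s,s']_*Y^p+O(\rho^{1+\theta}).$$
The commutator $[s,s']$ is $ss'$ on $V$ and $-s's$ on $H$. The first case now gives the formula on $V$. In the second case the holonomy is the holonomy on $H$ multiplied by the determinant of the holonomy on $V$, and we get the formula on $H$.
\end{proof}

\subsection{Confining the twist.}\label{twist}

\begin{prop}\label{confine}
There is a parallel subbundle $V'\neq V$ such that every twist $s_p(x)$ has image in $V'_p$.
\end{prop}
\begin{proof}
Let $S_p\subset\Hom(H_p,V_p)$ and $S'_p\subset\Hom(V_p,H_p)$ be the spans of all the $s_p(x)$ and all the $s'_p(y)$. They are invariant under the flow, and their dimensions are lower semicontinuous. The set $\mathcal U$ where both dimensions are maximal is open and, by ergodicity, has full measure. On $\mathcal U$ both families are continuous. By the Reduction Theorem they extend from $\mathcal U$ to parallel subbundles, which we again call $S$ and $S'$. By continuity, $s_p(x)\in S_p$ for every $p$. The symmetry $\iota$ shows that $S=0$ if and only if $S'=0$.

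Fix a periodic point $p\in\mathcal U$ of period $T$, and put $\tau_0=\tau(p,T)$. Let $\mathcal G$ be the closed group of pairs $(A,B)\in GL(H_p)\times GL(V_p)$ such that $A$ is conformal, (\ref{det}) holds, and $BS_pA^{-1}=S_p$. It contains $K_p$. Let $\mathfrak g$ be its Lie algebra, and consider the bilinear map
$$c(s,s')=(s's,-ss').$$

\head{Claim:} $c(S_p,S'_p)\subset\mathfrak g$.

\medskip\noindent Choose bases $s_p(x_i)$ of $S_p$ and $s'_p(y_j)$ of $S'_p$. The points $x_{i,n}=\varphi^{-nT}x_i$ and $y_{j,n}=\varphi^{nT}y_j$ are within $\rho_n=O(e^{-2n\tau_0+\e n})$ of $p$. The holonomies in Lemma \ref{loop} belong to $\mathcal G$ and are within $O(\rho_n^{1-\e})$ of the identity. Therefore
$$\mathrm{dist}\big(c(s_p(x_{i,n}),s'_p(y_{j,n})),\ \mathfrak g\big)\lesssim\rho_n^{1+\theta}.$$
By (\ref{equiv}) and Lemma \ref{splitting}, a fixed $s\in S_p$ is a linear combination of the $s_p(x_{i,n})$ with coefficients $O(e^{n\tau_0+\e n})$. The same is true for $s'\in S'_p$. So the distance from $c(s,s')$ to $\mathfrak g$ is $O(e^{2n\tau_0+\e n}\rho_n^{1+\theta})$, which tends to zero. This proves the claim.

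\medskip Differentiating (\ref{det}) gives $-k\,\tr ss'=2l\,\tr s's$, so $\tr s's=0$. Since $s's$ is infinitesimally conformal, it is skew-symmetric. The element $c(s,s')$ of $\mathfrak g$ also preserves $S_p$, and it sends $s$ to $-2ss's$. Hence $ss's\in S_p$. Applying the trace identity to the pair $(ss's,s')$ gives $\tr(s's)^2=0$. For a skew-symmetric map this forces $s's=0$.

Let $V'$ be the span of the images of the elements of $S$. It is parallel, and we have shown that $S'$ annihilates it. If $V'=V$, then $S'=0$, so $S=0$ and $V'=0$. This contradicts $l\geq1$.
\end{proof}

\subsection{Constant bracket.}\label{bracket}

Enlarge $V'$ to a maximal proper parallel subbundle, and put $\bar V=V/V'$. This bundle is irreducible, so it has a parallel conformal structure. By Liv\v sic's theorem we can choose H\"older norms in the conformal classes of $H$ and $\bar V$ such that $D\varphi^t$ multiplies them by $e^\tau$ and $e^{2\tau}$. Then each holonomy is a similarity of $H$, and a similarity of $\bar V$ with the squared ratio. In particular, holonomies act isometrically on $\Lambda^2H^*\otimes\bar V$.

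Bars will denote reduction modulo $V'$. By (\ref{slopediff}) and Proposition \ref{confine}, $\bar\beta_p(x)$ depends only on $u_p(x)$. So $\bar\beta_p$ is a continuous $\bar V_p$-valued one-form on the vector space $H_p$. Let $\Omega_p=d\bar\beta_p$, in the sense of distributions. The polynomials in (\ref{flow}) and (\ref{base}) change $\bar\beta$ only by exact forms. Thus for $q\in W^{cu}(p)$, the form $\Omega_q$ is obtained from $\Omega_p$ by a translation of $H_p$ followed by $\Pi_{p,q}$.

\begin{prop}\label{constant}
Each $\Omega_p$ is a constant two-form. The resulting section $\Omega$ of $\Lambda^2H^*\otimes\bar V$ is parallel and has trivial kernel in $H$.
\end{prop}
\begin{proof}
Fix a smooth, compactly supported radial probability density $\chi$ on $\R^k$, and let $\chi_R$ be its dilate by $R$. The function $q\mapsto|(\Omega_q*\chi)(0)|$ is continuous on $SM$, so it is bounded by some $m$. Given $u\in H_p$ and $R>0$, there is $q\in W^{cu}(p)$ whose coordinates are centered at $u$ and are dilated by $1/R$. Hence $|(\Omega_p*\chi_R)(u)|\leq m$. Letting $R\to0$ shows that $\Omega_p$ is a bounded measurable form.

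Now we zoom in. Choose $x\in W^u(p)$ such that $u_p(x)$ is a Lebesgue point of $\Omega_p$, and let $q$ be a limit in $SM$ of points $\varphi^{t_n}x$ with $t_n\to\infty$. The forms $\Omega_{\varphi^{t_n}x}$ are blow-ups of $\Omega_p$ at that Lebesgue point, and they converge to $\Omega_q$ as distributions. So $\Omega_q$ is constant. The set of points with this property is closed and is a union of weak unstable leaves. It is therefore all of $SM$.

The section $\Omega$ is continuous and invariant along weak unstable leaves. If $q'\in W^s(q)$, the norm of $\Pi_{q,q'}\Omega_q-\Omega_{q'}$ is unchanged by the flow and tends to zero in forward time. So $\Omega$ is parallel. By Proposition \ref{irred}, it has trivial kernel unless it is zero.

For $x,x'\in W^u(p)$, with coordinates $(u,z)$ and $(u',z')$, set
$$\Theta_p(x,x')=\bar z'-\bar z-\int_{[u,u']}\bar\beta_p,$$
where $[u,u']$ is the straight segment. This depends continuously on all three points and transforms by $\Pi_{p,q}$ when $p$ is replaced by $q\in W^{cu}(p)$. If $\Omega=0$, it vanishes on the endpoints of every horizontal path. Lemma \ref{paths} would then make it vanish identically. This is false on a fast leaf, because $\bar V\neq0$.
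\end{proof}

\noindent The form $\bar\beta_p-\frac12\Omega_p(u,du)$ is closed and continuous, so it equals $df_p$ for a $C^1$ function $f_p$. Put $\zeta_p=\bar z_p-f_p(u_p)$. Along a horizontal path,
\begin{equation}\label{contact}
\dot\zeta=\tfrac12\Omega(u,\dot u).
\end{equation}
Moreover $\Theta(x,x')=\zeta'-\zeta-\frac12\Omega(u,u')$, which gives
\begin{equation}\label{cocycle}
\Theta(x,x'')=\Theta(x,x')+\Theta(x',x'')+\tfrac12\Omega(u'-u,u''-u').
\end{equation}

\subsection{The fast layer.}\label{fast}

\begin{prop}\label{zero}
The subbundle $V'$ is zero.
\end{prop}
\begin{proof}
A \emph{$V'$-segment} is a straight segment, in the coordinates of some chart, that is parallel to $V'$. We will show that every coordinate $u_{p'}$ is constant along every $V'$-segment on which it is defined. If $V'\neq0$, Lemma \ref{paths} then shows that $u_{p'}$ is constant, which is absurd.

Fix a change of chart $h$ from $p$ to $p'$, and work in a small neighborhood of a point of its domain. Write $U=u_{p'}\circ h$ and $\Theta'(x,x')=\Theta_{p'}(hx,hx')$. Let $x_1,x_2$ be the ends of a $V'$-segment of small length $\sigma$ in the chart at $p$. Proposition \ref{change} applies with $u=0$ and $\delta$ comparable to $\sigma^{1/2}$. Since $V'$ is parallel, that proposition and Lemma \ref{slope} give
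\begin{equation}\label{start}
|U(x_2)-U(x_1)|\lesssim\sigma^{(1+\theta)/2},\qquad|\Theta'(x_1,x_2)|\lesssim\sigma^{1+\theta/2}.
\end{equation}
Suppose that $|U(x_2)-U(x_1)|\lesssim\sigma^\nu$ for all such segments, where $(1+\theta)/2\leq\nu\leq1$. We will improve the exponent to $\nu+\theta/4$ on a smaller neighborhood.

First bisect the segment $n$ times and use (\ref{cocycle}):
$$|\Theta'(x_1,x_2)|\lesssim2^n(2^{-n}\sigma)^{1+\theta/2}+\sum_{j\leq n}2^j(2^{-j}\sigma)^{2\nu}.$$
Since $2\nu>1$, letting $n\to\infty$ gives
\begin{equation}\label{area}
|\Theta'(x_1,x_2)|\lesssim\sigma^{2\nu}.
\end{equation}

Next, put $T=\sigma^{\nu-\theta/4}$, so that $\sigma\leq T\leq\sigma^{1/2+\theta/4}$. For a unit vector $v\in H_p$, choose horizontal paths $x_i(t)$, $0\leq t\leq T$, starting at $x_i$ and satisfying $\dot u_p=v$. They have the same $u_p$ and the same $\bar z_p$ at all times, so they remain the ends of a $V'$-segment. By (\ref{slopediff}) and Lemma \ref{slope}, its length $\sigma(t)$ changes at a rate $O(\sigma(t)^{1/2-\e})$. Thus $\sigma(t)\leq2\sigma$ for $t\leq T$.

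Write $U_i(t)=U(x_i(t))$ and $\Delta(t)=U_2(t)-U_1(t)$. Corollary \ref{horiz} gives $\dot U_i=L(x_i(t))v$. Since $L$ is H\"older,
$$\Delta(t)=\Delta(0)+O(T\sigma^{\theta/2}),\qquad\dot U_i=L(x_1)v+O(T^{\theta/2}).$$
The paths $hx_i(t)$ are horizontal, so by (\ref{contact}),
$$\frac{d}{dt}\Theta'(x_1(t),x_2(t))=\tfrac12\Omega(\Delta,\dot U_1+\dot U_2).$$
Integrate over $[0,T]$ and apply (\ref{area}) at both ends. This yields
$$T\,|\Omega(\Delta(0),L(x_1)v)|\lesssim\sigma^{2\nu}+T^2\sigma^{\theta/2}+T^{1+\theta/2}|\Delta(0)|.$$
As $\Omega$ has trivial kernel, we can choose $v$ so that the left side is at least a fixed multiple of $T|\Delta(0)|$. For small $\sigma$ the last term is absorbed, leaving
$$|\Delta(0)|\lesssim\sigma^{2\nu}/T+T\sigma^{\theta/2}\lesssim\sigma^{\nu+\theta/4}.$$

Starting from (\ref{start}), finitely many such steps give an exponent greater than one. Hence $U$ is locally constant along $V'$-segments.
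\end{proof}

\subsection{Conjugating the group.}\label{conj}

We now have $\bar V=V$, and $V$ is irreducible. The image of $\Omega:\Lambda^2H\to V$ is parallel and nonzero, so $\Omega$ is onto. Fix $p$, and let $N=H_p\oplus V_p$ with the product
$$(u,\zeta)(u',\zeta')=(u+u',\ \zeta+\zeta'+\tfrac12\Omega_p(u,u')).$$
This is a Carnot group of step two. We give it the Carnot--Carath\'eodory metric defined by the norm on $H_p$. The map $(u_p,\zeta_p)$ is a $C^1$ diffeomorphism from $W^u(p)$ to $N$. By (\ref{contact}), it identifies our horizontal paths with the $C^1$ horizontal paths of $N$. Extend it to a homeomorphism $F:\partial\to N\cup\{\infty\}$ by setting $F(p^-)=\infty$.

In this chart, an element $\gamma\in\Gamma$ acts by the deck transformation from $W^u(p)$ to $W^u(\gamma p)$, followed by the change of chart back to $W^u(p)$. The deck transformation preserves $|\dot u|$. The map $L(x)$ of Corollary \ref{horiz} is a product of holonomies, so it is a similarity. Therefore $F\gamma F^{-1}$ takes horizontal paths to horizontal paths, and multiplies their speed by a positive continuous function of position. The same holds for its inverse. Distances in $N$ are computed by piecewise $C^1$ horizontal paths, so $F\gamma F^{-1}$ is conformal. This proves Theorem \ref{boundary}.

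\section{Application: Rigidity of Lyapunov spectra.}\label{application}

We now deduce Theorem \ref{main}, using the map $F$ of Section \ref{conj}. Local symmetry is unaffected by passing to a finite cover. Note that $k\geq2$, since $\Omega\neq0$, and so $\dim\partial\geq3$.

\subsection{Showing $\Gamma$ is a lattice.}

Conformal maps of Carnot groups are $1$-quasiconformal, and hence smooth by Capogna and Cowling \cite{CC}. Cowling and Ottazzi \cite{CO} prove that one of the following holds for $N$.
\begin{enumerate}
\item Every conformal map between connected open subsets of $N$ is the restriction of a composition of a translation, a dilation and an isometric automorphism.
\item The group $N$ is the nilpotent Iwasawa group of a rank one symmetric space $X$, and every such map is the restriction of the action of an isometry of $X$ on $\partial X=N\cup\{\infty\}$.
\end{enumerate}
Some element of $\Gamma$ moves $p^-$, so the first alternative is impossible. Thus $F$ conjugates $\Gamma$ into $\mathrm{Isom}(X)$, and we use it to identify $\partial$ with $\partial X$. The action of $\Gamma$ on distinct triples is proper and cocompact, so $\Gamma$ is a torsion-free uniform lattice. Let $\ell_0(\gamma)$ be the translation length of $\gamma$ on $X$.

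\subsection{Comparing lengths.}

Let $G$ be the identity component of $\mathrm{Isom}(X)$, and let $\mathcal H$ be the $G$-invariant horizontal distribution on $\partial X$. Our horizontal paths are exactly the $C^1$ paths tangent to $\mathcal H$. This holds in $N$ by construction, and near $\infty$ by $\Gamma$-invariance.

\begin{prop}\label{crossratio}
The cross ratio $b$ of $\widetilde M$ is $G$-invariant.
\end{prop}
\begin{proof}
By Corollary \ref{horiz} and its stable counterpart, taking velocities of paths gives linear isomorphisms
$$\mathcal H_{q^+}\to H_q,\qquad\mathcal H_{q^-}\to H^s_q\qquad(q\in S\widetilde M).$$
They are continuous in $q$ and commute with $\Gamma$ and with the flow. So $\omega$ defines bilinear forms $\omega_{\xi,\eta}$ on $\mathcal H_\xi\times\mathcal H_\eta$, for $\xi\neq\eta$, which are continuous and $\Gamma$-invariant.

Let $\kappa_1,\kappa_2$ be disjoint piecewise horizontal paths. Cut each into short pieces, and use (\ref{stokes}) and the additivity of $b$. In the limit we get
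\begin{equation}\label{integral}
b(\kappa_1(0),\kappa_1(1);\kappa_2(0),\kappa_2(1))=\int_0^1\!\!\int_0^1\omega_{\kappa_1(t),\kappa_2(t')}(\dot\kappa_1(t),\dot\kappa_2(t'))\,dt\,dt'.
\end{equation}

The group $G$ is transitive on distinct pairs. Fix a pair $(\xi,\eta)$, and let $A$ be the group of transvections along the geodesic joining them. It scales $\mathcal H_\xi$ and $\mathcal H_\eta$ by reciprocal factors. Hence $g\mapsto g^*\omega_{g\xi,g\eta}$ is a continuous, right $A$-invariant function on $(\Gamma\cap G)\backslash G$. By Moore's theorem \cite{Mo}, $A$ acts ergodically on this space, so the function is constant. Thus the right side of (\ref{integral}) is $G$-invariant.

Finally, any two disjoint pairs of points can be joined by disjoint piecewise horizontal paths. Indeed, a piecewise $C^1$ path does not disconnect a sphere of dimension at least three, and connected open sets are horizontally connected by Chow's theorem.
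\end{proof}

\noindent The stabilizer in $G$ of an ordered pair $(\xi,\xi')$ is the product of a compact group and a group of transvections. By Proposition \ref{crossratio} and additivity, the function
$$g\mapsto b(\xi,\xi';\eta,g\eta)$$
on this stabilizer does not depend on $\eta$, and is a continuous homomorphism to $\R$. It vanishes on the compact factor, so it is a multiple of signed translation length. The multiple is the same for all pairs, since $G$ is transitive on them.

Applying this to the fixed points of $\gamma\in\Gamma\cap G$ gives $\ell(\gamma)=c\,\ell_0(\gamma)$, for a constant $c>0$. Taking powers extends the equality to all of $\Gamma$. After rescaling $X$, the manifolds $M$ and $\Gamma\backslash X$ therefore have the same marked length spectrum.

By Hamenst\"adt's theorem \cite{H2}, which builds on \cite{BCG}, a closed negatively curved manifold with the marked length spectrum of a closed negatively curved locally symmetric manifold of dimension at least three is isometric to it. This completes the proof of Theorem \ref{main}.

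\begin{thebibliography}{99}\small
\bibitem{BCG} G. Besson, G. Courtois and S. Gallot, Entropies et rigidit\'es des espaces localement sym\'etriques de courbure strictement n\'egative, \emph{Geom. Funct. Anal.} 5 (1995).
\bibitem{BG} J. Bochi and N. Gourmelon, Some characterizations of domination, \emph{Math. Z.} 263 (2009).
\bibitem{Bo} R. Bowen, Symbolic dynamics for hyperbolic flows, \emph{Amer. J. Math.} 95 (1973).
\bibitem{B1} C. Butler, Rigidity of equality of Lyapunov exponents for geodesic flows, \emph{J. Differential Geom.} 109 (2018).
\bibitem{B2} C. Butler, Characterizing symmetric spaces by their Lyapunov spectra, arXiv:1709.08066.
\bibitem{CC} L. Capogna and M. Cowling, Conformality and $Q$-harmonicity in Carnot groups, \emph{Duke Math. J.} 135 (2006).
\bibitem{CNS} C. Connell, T. Nguyen and R. Spatzier, Hyperbolic rank rigidity for manifolds of $\frac14$-pinched negative curvature, \emph{Ergodic Theory Dynam. Systems} 40 (2020).
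\bibitem{CO} M. Cowling and A. Ottazzi, Conformal maps of Carnot groups, \emph{Ann. Acad. Sci. Fenn. Math.} 40 (2015).
\bibitem{DG} J. DeWitt and A. Gogolev, Dominated splitting from constant periodic data and global rigidity of Anosov automorphisms, \emph{Geom. Funct. Anal.} 34 (2024).
\bibitem{D} T. Dymarz, Large scale geometry of certain solvable groups, \emph{Geom. Funct. Anal.} 19 (2010).
\bibitem{DFX} T. Dymarz, D. Fisher and X. Xie, A fibered Tukia theorem for nilpotent Lie groups, arXiv:2305.16149.
\bibitem{F} P. Foulon, Feuilletages des sph\`eres et dynamiques Nord-Sud, \emph{C. R. Acad. Sci. Paris} 318 (1994).
\bibitem{GK} M. Guysinsky and A. Katok, Normal forms and invariant geometric structures for dynamical systems with invariant contracting foliations, \emph{Math. Res. Lett.} 5 (1998).
\bibitem{H1} U. Hamenst\"adt, A geometric characterization of negatively curved locally symmetric spaces, \emph{J. Differential Geom.} 34 (1991).
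\bibitem{H2} U. Hamenst\"adt, Cocycles, symplectic structures and intersection, \emph{Geom. Funct. Anal.} 9 (1999).
\bibitem{Ha} B. Hasselblatt, Regularity of the Anosov splitting and of horospheric foliations, \emph{Ergodic Theory Dynam. Systems} 14 (1994).
\bibitem{K1} B. Kalinin, Liv\v sic theorem for matrix cocycles, \emph{Ann. of Math.} 173 (2011).
\bibitem{K2} B. Kalinin, Non-stationary normal forms for contracting extensions, in \emph{A Vision for Dynamics in the 21st Century}, Cambridge University Press, 2024.
\bibitem{KS1} B. Kalinin and V. Sadovskaya, Cocycles with one exponent over partially hyperbolic systems, \emph{Geom. Dedicata} 167 (2013).
\bibitem{KS2} B. Kalinin and V. Sadovskaya, Normal forms on contracting foliations: smoothness and homogeneous structure, \emph{Geom. Dedicata} 183 (2016).
\bibitem{Mo} C. C. Moore, Ergodicity of flows on homogeneous spaces, \emph{Amer. J. Math.} 88 (1966).
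\bibitem{OA} OpenAI, Entropy equality and local symmetry in negative curvature, preprint, September 2026, github.com/openai/math.
\bibitem{O} J.-P. Otal, Sur la g\'eom\'etrie symplectique de l'espace des g\'eod\'esiques d'une vari\'et\'e \`a courbure n\'egative, \emph{Rev. Mat. Iberoamericana} 8 (1992).
\bibitem{T} P. Tukia, On quasiconformal groups, \emph{J. Analyse Math.} 46 (1986).
\end{thebibliography}

\end{document}
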